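\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\intr}{int}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Length distortion and Rickman's Picard theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Picard's theorem holds with its classical constant in every dimension for mappings of bounded length distortion: an $n$-manifold of at least linear volume growth which receives such a map from $\R^n$ has at most two ends. This disproves the theorem from which Drasin and Pankka deduced the sharpness of Rickman's Picard theorem. We determine exactly which volume growths allow more ends, by a construction which restores that sharpness for all $n\ge3$. We also give versions for quasiregular values and for cohomology.
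\end{abstract}

\maketitle

\section{Introduction}

Quasiregular maps carry much of the geometric theory of holomorphic functions over to $n$ real dimensions. Throughout, $N$ is a connected, oriented Riemannian $n$-manifold without boundary, and $n\ge2$. A continuous map $f\in W^{1,n}_\loc(\R^n,N)$ is \emph{$K$-quasiregular} if $|Df|^n\le KJ_f$ almost everywhere (a.e.). The basic result on the values of such maps is the following \cite{R80}.

\begin{thm}[Rickman's Picard Theorem]\label{thm:rickman}
The number of points omitted by a non-constant $K$-quasiregular map $\R^n\to\Sp^n$ is bounded in terms of $n$ and $K$.
\end{thm}

In the plane the bound is two for every $K$, while in dimension three Rickman constructed maps omitting any given finite set \cite{R85}. In this article we show that the number two nevertheless has a meaning in all dimensions, and we find the exact geometric cost of exceeding it.

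A locally Lipschitz map $f\colon\R^n\to N$ has \emph{$L$-bounded length distortion}, or is \emph{$L$-BLD}, if
\begin{equation}\label{eq:bld}
J_f(x)>0\quad\text{and}\quad L^{-1}|\xi|\le|Df(x)\xi|\le L|\xi|
\end{equation}
for a.e.\ $x$ and all $\xi\in\R^n$. If such a map exists, $N$ is called \emph{BLD-elliptic} \cite{LP}. The exponential function and its spatial analogue, the Zorich map, are BLD maps onto the twice punctured sphere with the metric of the cylinder $\Sp^{n-1}\times\R$. The omitted values thus appear as the ends of the target. We fix $o\in N$ and write $V(r)=\vol B(o,r)$.

\begin{thm}\label{thm:main}
Suppose that there is an $L$-BLD map $\R^n\to N$ and that $N$ has at least three ends. Then there are $\eps=\eps(n,L)>0$ and $C\ge1$ such that
\begin{equation}\label{eq:growth}
C^{-1}\Bigl(\frac Rr\Bigr)^{\eps}\le\frac{V(R)}{V(r)}\le C\Bigl(\frac Rr\Bigr)^{1-\eps}\qquad\text{for }1\le r\le R.
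\end{equation}
In particular, a BLD-elliptic manifold with $\limsup_{r\to\infty}V(r)/r>0$ has at most two ends.
\end{thm}

The last assertion covers all open manifolds of bounded geometry, and its bound depends on neither $n$ nor $L$. The condition \eqref{eq:growth} cannot be improved.

\begin{thm}\label{thm:existence}
Let $n\ge3$, let $Y\subset\Sp^n$ be a finite set of at least three points, and let $v\colon[1,\infty)\to(0,\infty)$ be any function which satisfies \eqref{eq:growth}, in place of $V$, for some $\eps>0$ and $C\ge 1$. Then $\Sp^n\setminus Y$ has a complete BLD-elliptic metric which is conformal to the spherical one and for which $V$ is comparable to $v$. In particular, there is a quasiregular map $\R^n\to\Sp^n$ which omits exactly the points of $Y$.
\end{thm}

\subsection{Background on the Picard theorem and its sharpness}

Other proofs of Theorem \ref{thm:rickman} were found by Eremenko and Lewis \cite{EL} and by Bonk and Poggi-Corradini \cite{BP}. Holopainen and Rickman \cite{HoR} showed that the target of a non-constant $K$-quasiregular map $\R^n\to N$ has at most $q(n,K)$ ends. This is the closest earlier result to Theorem \ref{thm:main}, and it gives a bound depending on $n$ and $L$.

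The last assertion of Theorem \ref{thm:existence} is due to Rickman \cite{R85} for $n=3$. For general $n$ it is the main result of Drasin and Pankka \cite[Theorem 1.1]{DP}. They deduce it from \cite[Theorem 1.2]{DP}, which asserts that for $n\ge3$ a sphere with any number $q\ge3$ of punctures is BLD-elliptic when its ends are isometric to half-cylinders. Such a manifold has linear volume growth. Thus \emph{Theorem \ref{thm:main} shows that \cite[Theorem 1.2]{DP} is false}, for every $n\ge 3$ and $q\ge3$. We have not tried to locate the faulty step of that construction, or to decide whether it can be repaired. Our proof of Theorem \ref{thm:existence} does not depend on it, and shows that \cite[Theorem 1.1]{DP} is correct. The cylinders have to be replaced by ends which narrow at a power rate, and the power may be arbitrarily small.

\subsection{A single-value version}

A map $f\in W^{1,n}_\loc(\R^n,\R^n)$ has a \emph{$(K,\Sigma)$-quasiregular value} at $y\in\R^n$ if
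\begin{equation}\label{eq:qrv}
|Df|^n\le KJ_f+|f-y|^n\Sigma\qquad\text{a.e.}
\end{equation}
Kangasniemi and Onninen \cite{KO} extended Theorem \ref{thm:rickman} to such values, and Kangasniemi and Zhu \cite{KZ} proved the corresponding Great Picard theorem. In \cite{KO} the classical constant is obtained for $n=2$. We obtain it in every dimension, provided that the length distortion is bounded near the one value $\infty$.

\begin{thm}\label{thm:value}
Let $K\ge1$ and $0\le\Sigma\in L^1(\R^n)$. Let $f\in W^{1,n}_\loc(\R^n,\R^n)$ be continuous and unbounded, and suppose that for some $L,T\ge1$ we have
\begin{equation}\label{eq:bldinfty}
J_f>0,\qquad L^{-1}|f||\xi|\le|Df\,\xi|\le L|f||\xi|\quad(\xi\in\R^n)
\end{equation}
a.e.\ in $\{|f|>T\}$. Then $f$ has at most one omitted $(K,\Sigma)$-quasiregular value.
\end{thm}

For $\Sigma=0$ this is a statement about ordinary quasiregular maps: \emph{if $f\colon\R^n\to\R^n$ is non-constant and quasiregular, and $|Df|$ is comparable to $|f|$ where $|f|$ is large, then $f$ omits at most one point.}

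\subsection{A cohomological version}

Prywes \cite{P} proved that a closed manifold which receives a non-constant quasiregular map from $\R^n$ satisfies $\dim H^k(N;\R)\le\binom nk$. This sharpened a theorem of Bonk and Heinonen \cite{BH}, and was refined by Heikkil\"a and Pankka \cite{HP}; see also \cite{PS} for compact BLD-elliptic spaces. Theorem \ref{thm:existence} rules out such a bound for open manifolds. However, a sharp bound does hold for the space $H^k_b(N)$ of de Rham classes which have a bounded representative.

\begin{thm}\label{thm:cohomology}
Let $N$ be BLD-elliptic, let $s=\limsup_{r\to\infty}\log V(r)/\log r$, and let $m=\lfloor n-s\rfloor$. Then
\[
\dim H^k_b(N)\le\binom mk\qquad\text{for every }k.
\]
If $N$ is open, then $m\le n-1$.
\end{thm}

Equality holds for the product of a flat $m$-torus and $\R^{n-m}$. If $N$ is open with cylindrical ends, then every class has a bounded representative, so $\dim H^k(N;\R)\le\binom{n-1}k$. The case $k=n-1$ again gives at most two ends.

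\subsection{Main ideas of the proofs}

As in \cite{EL}, we view the map from far away. Three ends then produce three disjoint open sets with a common boundary, and path lifting shows that each has positive lower density at every boundary point. This alone is not a contradiction. The additional observation is that linear volume growth gives these sets locally finite perimeter. A set of finite perimeter occupies half of the space at a typical boundary point, which leaves no room for three of them.

The examples must therefore have a fractal common boundary. We follow the general plan of \cite{R85,DP}, in which $q$ regions send branches towards each other on all scales. The main difficulty is to extend branched covers without taking the omitted values. We first extend with no regard to these values, and then remove the unwanted preimages by sewing in a sphere along a tree. The tree must be mapped injectively, which is possible when $n\ge3$.

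\subsection{The structure of this paper}

Section \ref{s:prelim} contains the volume estimates. Theorems \ref{thm:main}, \ref{thm:value} and \ref{thm:cohomology} are proved in Sections \ref{s:main}, \ref{s:value} and \ref{s:cohomology}, which are independent of each other. Section \ref{s:extension} develops the extension method, and Section \ref{s:examples} uses it to prove Theorem \ref{thm:existence}.

\section{Preliminaries on BLD maps}\label{s:prelim}

We write $|E|$ for Lebesgue measure, and $A\lesssim_{a,b}B$ if $A\le CB$ with $C$ depending only on $a$ and $b$.

Let $f\colon\R^n\to N$ be $L$-BLD. Then $f$ is discrete, open and sense-preserving, and it changes the length of every path by a factor of at most $L$. Up to orientation, these properties are equivalent to \eqref{eq:bld}; see \cite{MV}. Let $i(x,f)$ be the local index, and let $\nu(y,E)$ be the sum of $i(x,f)$ over $x\in E\cap f^{-1}\{y\}$.

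We use the path lifting theorem \cite[Theorem II.3.2]{Rbook}, whose proof is local in the target. Given a path starting at $y$ and finitely many preimages $x_l$ of $y$, it provides $i(x_l,f)$ maximal lifts starting at each $x_l$, such that at any time at most $i(x,f)$ of them are at any given point $x$. If the path is rectifiable, then the lifts have finite length and hence cover the whole path. Therefore
\begin{equation}\label{eq:lift}
B(f(x),r)\subset f(B(x,Lr)),
\end{equation}
and $\nu(y,B(0,r))\le\nu(y',B(0,r+L\rho))$ whenever $d(y,y')<\rho$. In particular, $f$ is onto and $N$ is complete. We may thus always assume that $f(0)=o$.

\begin{lemma}\label{lem:volume}
For $0<r\le R$ and $t\ge1$, we have
\begin{align}
|B(0,tR)\cap f^{-1}B(o,r)|&\lesssim_{n,L}t^nR^n\,V(r)/V(R),\label{eq:upper}\\
|B(0,3LR)\cap f^{-1}B(o,r)|&\gtrsim_{n,L}R^n\,V(r)/V(R).\label{eq:lower}
\end{align}
Moreover, $V(R)/V(r)\lesssim_{n,L}(R/r)^n$. If $N$ is open, then $V(R)/V(r)\gtrsim_{n,L}(R/r)^\eps$ for some $\eps=\eps(n,L)>0$.
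\end{lemma}

\begin{proof}
Let $A,A'\subset B(o,R)$ be Borel sets. Integrate the inequality for $\nu$ over $A\times A'$. The image of the branch set is null and $L^{-n}\le J_f\le L^n$, so the area formula gives, for all $a>0$,
\[
\vol(A')\,|B(0,a)\cap f^{-1}A|\le L^{2n}\vol(A)\,|B(0,a+2LR)\cap f^{-1}A'|.
\]
The choice $A=B(o,r)$, $A'=B(o,R)$, $a=tR$ gives \eqref{eq:upper}. Exchanging the two sets and taking $a=R/L$ gives \eqref{eq:lower}. As $B(0,r/L)\subset f^{-1}B(o,r)$, the upper bound for $V(R)/V(r)$ follows from \eqref{eq:upper}. It holds for balls with any center. If $N$ is open, choose $y$ with $d(o,y)=2r$. Then, with $c=c(n,L)>0$,
\[
V(3r)\ge V(r)+\vol B(y,r)\ge V(r)+c\vol B(y,3r)\ge(1+c)V(r),
\]
and the last claim follows by iteration.
\end{proof}

We also need two facts about a set $W\subset\R^n$ of locally finite perimeter, that is, with $\chi_W\in BV_\loc(\R^n)$; see \cite[Theorems 3.59 and 3.61]{AFP}. By Federer's theorem, $W$ has density $0$, $1/2$ or $1$ at $\cH^{n-1}$-a.e.\ point. By De Giorgi's theorem, if neither $W$ nor its complement is null, then there is $x\in\partial W$ such that $(W-x)/r$ converges locally in measure to a half-space as $r\to0$.

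\section{The proof of Theorem \ref{thm:main}}\label{s:main}

\begin{prop}\label{prop:gap}
There is $\Lambda=\Lambda(n,L)>2$ with the following property. If there is an $L$-BLD map $\R^n\to N$ and $N\setminus\overline B(o,r)$ has at least three unbounded components, then $V(2\Lambda r)\le\frac12\Lambda V(2r)$.
\end{prop}

\begin{proof}
Suppose that the claim fails for $\Lambda=i$, for every integer $i\ge3$. We obtain $L$-BLD maps $f_i\colon\R^n\to N_i$, points $o_i=f_i(0)$, and radii $r_i$ and $R_i=2ir_i$ with
\begin{equation}\label{eq:linear}
V_i(2r_i)/V_i(R_i)<4r_i/R_i.
\end{equation}
Let $E_{i1},E_{i2},E_{i3}$ be distinct unbounded components of $N_i\setminus\overline B(o_i,r_i)$. Let $\rho_{ij}$ equal $d(\cdot,o_i)-r_i$ on $E_{ij}$ and zero elsewhere, and put
\[
u_{ij}(x)=R_i^{-1}\rho_{ij}(f_i(R_ix)).
\]
These functions are $L$-Lipschitz and vanish at $0$. After passing to a subsequence, $u_{ij}\to u_j$ locally uniformly. The three open sets $W_j=\{u_j>0\}$ are disjoint. Let
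\[
Z=\bigl\{x:\liminf_{i\to\infty}R_i^{-1}d(f_i(R_ix),o_i)=0\bigr\}.
\]
This set is closed, it contains $0$, and every $u_j$ vanishes on it.

We claim first that $\partial W_j=Z$, and that $W_j$ has positive lower density at every $x\in Z$. Let $t>0$. Since $E_{ij}$ is unbounded, it contains a point at which $\rho_{ij}=tR_i$. By \eqref{eq:lift} and a passage to the limit, there is $x'$ with $|x'-x|\le Lt$ and $u_j(x')=t$. Hence $B(x',t/L)\subset W_j$. This proves the density claim and the inclusion $Z\subset\partial W_j$. Conversely, the functions $R_i^{-1}d(f_i(R_i\,\cdot),o_i)$ are $L$-Lipschitz and converge to $u_j$ on $W_j$, so they converge to zero on $\partial W_j$. We note that $Z$ has no density points, and so $|Z|=0$.

We claim next that $W_j$ has locally finite perimeter. Let
\[
v_{ij}=\min(1,R_iu_{ij}/r_i).
\]
Then $v_{ij}\to1$ on $W_j$. If $u_j(x)=0$ and $v_{ij}(x)>0$ for infinitely many $i$, then $x\in Z$. Thus $v_{ij}\to\chi_{W_j}$ outside $Z$, and hence in $L^1_\loc$. We have $|\nabla v_{ij}|\le LR_i/r_i$, and $\nabla v_{ij}(x)=0$ at a.e.\ $x$ with $f_i(R_ix)\notin B(o_i,2r_i)$. By \eqref{eq:upper} and \eqref{eq:linear},
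\[
\int_{B(0,t)}|\nabla v_{ij}|\lesssim_{n,L}\frac{R_i}{r_i}\,t^n\,\frac{V_i(2r_i)}{V_i(R_i)}\le4t^n\qquad(t\ge1).
\]
The claim follows from the lower semicontinuity of the variation.

The set $Z$ meets every segment from a ball in $W_1$ to a ball in $W_2$, so $\cH^{n-1}(Z)>0$. By Federer's theorem, there is a point of $Z$ at which each $W_j$ has density $0$, $1/2$ or $1$. We have excluded the value $0$. Thus three disjoint sets have density at least $1/2$ at the same point, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $N$ has at least three ends, then Proposition \ref{prop:gap} applies for all large $r$. Iterating it gives the upper bound in \eqref{eq:growth} with $\eps=\log2/\log\Lambda$. The lower bound is in Lemma \ref{lem:volume}.
\end{proof}

\section{The proof of Theorem \ref{thm:value}}\label{s:value}

Here we control the perimeter of only one of the limiting sets, and Harnack's inequality takes care of the others. The argument is similar in spirit to the study of free boundaries by Alt and Caffarelli \cite{AC}.

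Suppose that $f$ omits two distinct $(K,\Sigma)$-quasiregular values $y_1,y_2$. We may assume that $T\ge2|y_j|+2$. Put $u=\log^+(|f|/T)$ and $h_j=\log|f-y_j|$. Then $u$ is $L$-Lipschitz, and
\begin{equation}\label{eq:bounded}
h_j^+-u\quad\text{and}\quad\min(h_1^-,h_2^-)\quad\text{are bounded.}
\end{equation}
For a function $g$ we write $g_R(x)=g(Rx)/R$. Along a sequence $R\to\infty$, the functions $u_R$ converge locally uniformly to some $U$ with $U(0)=0$. Let $W=\{U>0\}$.

By \eqref{eq:bldinfty}, $f$ is $L$-BLD on $\{|f|>T\}$ for the target metric $|dy|/|y|$. Lifting outward rays shows that $\max_{\overline B(x,r)}u\ge r/L$ whenever $u(x)>0$. Such points exist, so $W\ne\emptyset$ and
\begin{equation}\label{eq:nondeg}
\max_{\overline B(x,r)}U\ge r/L\qquad\text{for }x\in\overline W,\ r>0.
\end{equation}

\subsection{Caccioppoli inequalities}
Let $y$ be $y_1$ or $y_2$, and put $h=\log|f-y|$ and $G=(h,(f-y)/|f-y|)$. As a map into $\R\times\Sp^{n-1}$, it satisfies $|DG|=|Df|/|f-y|$ and $J_G=J_f/|f-y|^n$. Hence $|DG|^n\le KJ_G+\Sigma$, as in \cite{KO}. The pull-back of the volume form of $\Sp^{n-1}$ is weakly closed. Integration by parts therefore gives
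\begin{equation}\label{eq:stokes}
\int\eta^n\Phi'(h)J_G\le n\int\eta^{n-1}|\nabla\eta|\,|\Phi(h)|\,|DG|^{n-1}
\end{equation}
for test functions $\eta\ge0$ and non-decreasing piecewise $C^1$ functions $\Phi$. If $\Phi$ vanishes wherever $\Phi'$ does, then Young's inequality and rescaling yield
\begin{equation}\label{eq:cacc}
\int\eta^n\Phi'(h_R)|\nabla h_R|^n\lesssim_{n,K}\int|\nabla\eta|^n\frac{|\Phi(h_R)|^n}{\Phi'(h_R)^{n-1}}+\frac{\|\Sigma\|_{1}}{R^n}\,\|\eta^n\Phi'(h_R)\|_\infty,
\end{equation}
where $0/0=0$.

Let $B$ be a ball which meets $W$. By \eqref{eq:bounded}, there is $M$ with $h_R\le M-1$ on $2B$ for all $R\ge 1$. The choice $\Phi(t)=(M-t)^{1-n}$ bounds $\nabla\log(M-h_R)$ in $L^n(B)$. Since $h_R\to U$ locally uniformly in $W$, the functions $\log(M-h_R)$ are bounded in $W^{1,n}(B)$. By Trudinger's exponential integrability, $h_R$ is bounded in $L^n(B)$. The choice $\Phi(t)=t$ now bounds $h_R$ in $W^{1,n}_\loc(\R^n)$.

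Thus, along a subsequence, $(h_j)_R\to H_j$ in $L^n_\loc$ and weakly in $W^{1,n}_\loc$, where $H_j^+=U$ and $H_1^-H_2^-=0$. Taking $\Phi(t)=\pm(t-c)^\pm$ in \eqref{eq:cacc}, we obtain
\[
\int\eta^n|\nabla(H_j-c)^\pm|^n\lesssim_{n,K}\int|\nabla\eta|^n\bigl((H_j-c)^\pm\bigr)^n\qquad(c\in\R).
\]
That is, $H_j$ belongs to a homogeneous De Giorgi class. It is therefore continuous, and every function $g=c\pm H_j$ satisfies Harnack's inequality $\sup_Bg\lesssim_{n,K}\inf_Bg$ whenever $g\ge0$ on $2B$ \cite{DT}. Since $H_1(0)\le0$ and $H_1>0$ on $W$, it follows that $H_1$ is negative somewhere. So the complement of $W$ is not null.

\subsection{Completing the proof}
Inequality \eqref{eq:stokes} also holds for $y=0$ and $\Phi(h)=\min(u,\delta R)$, as this function vanishes where $|f|\le T$. In view of \eqref{eq:bldinfty}, it gives $|B\cap\{0<u_R<\delta\}|\lesssim_{n,L,B}\delta$ for every ball $B$. Hence
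\[
\int_B|\nabla\min(u_R/\delta,1)|\lesssim_{n,L,B}1.
\]
Letting $R\to\infty$ and then $\delta\to0$, we see that $W$ has locally finite perimeter.

By De Giorgi's theorem, there is $x\in\partial W$ at which $(W-x)/r$ converges to a closed half-space $P$. The functions $z\mapsto H_j(x+rz)/r$ vanish at $0$ and are at most $L|z|$. By Harnack's inequality they are locally bounded and equicontinuous. Along a sequence $r\to0$ they converge locally uniformly to functions $\widehat H_j$, which again satisfy Harnack's inequality, and $\widehat H_1^-\widehat H_2^-=0$.

Since $\{H_j>0\}=W$, we have $\widehat H_j\ge0$ on $P$ and $\widehat H_j\le0$ outside $P$. By \eqref{eq:nondeg}, $\widehat H_j$ is not identically zero. As it vanishes at $0$, it must be negative somewhere. Harnack's inequality for $-\widehat H_j$ then makes it negative on all of $\R^n\setminus P$. This holds for both $j$, which contradicts $\widehat H_1^-\widehat H_2^-=0$. \qed

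\section{The proof of Theorem \ref{thm:cohomology}}\label{s:cohomology}

We rescale pull-backs of forms, as in \cite{P,HP,BGM}. For open $N$ the limits are singular measures, and we use an elementary version of the dimension estimate for divergence-free measures in \cite{ADHR}.

By Lemma \ref{lem:volume}, $0\le s\le n$, and $s>0$ if $N$ is open. We may assume that $1\le k\le n$. Choose $\sigma\ge0$ and $R_i\to\infty$ such that
\begin{equation}\label{eq:peaks}
n-\sigma<m+1,\qquad V(r)/V(R_i)\le(r/R_i)^\sigma\quad\text{for }1\le r\le R_i.
\end{equation}
If $s=0$, we take $\sigma=0$. Otherwise we take $\sigma$ slightly less than $s$, and let $R_i$ be points at which the unbounded function $V(r)/r^\sigma$ equals its maximum over $[1,R_i]$.

Let $\alpha_1,\dots,\alpha_p$ be bounded closed $k$-forms with linearly independent classes, and suppose that $p>\binom mk$. By Poincar\'e duality, there are compactly supported closed forms $\beta_1,\dots,\beta_p$ with $\int_N\alpha_j\wedge\beta_l=\delta_{jl}$.

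\subsection{The limit measures}
For a form $\omega$ on $N$, let $\omega^i$ be the form whose coefficients at $x$ are those of $f^*\omega$ at $R_ix$. This operation preserves wedge products, and $(d\omega)^i=R_i^{-1}d(\omega^i)$. If $\omega$ has compact support, then $V(R_i)\omega^i$ is bounded in $L^1_\loc$ by \eqref{eq:upper}. Passing to a subsequence, we may assume that $V(R_i)\beta_j^i$ converges weakly to a closed form $T_j$ with measure coefficients.

Fix a compactly supported $n$-form $\omega_0\ge0$ of integral one which is positive on $\overline B(o,1)$. We may assume that $V(R_i)\omega_0^i$ converges to a measure $\mu$, and $\mu\ne0$ by \eqref{eq:lower}. Any other compactly supported $n$-form of integral one gives the same limit, since it differs from $\omega_0$ by the differential of a compactly supported form.

We may also assume that $R_i^{-1}d(f(R_i\,\cdot),o)$ converges to an $L$-Lipschitz function $u$. Then $\mu$ is supported in $Z=\{u=0\}$. By \eqref{eq:upper} and \eqref{eq:peaks}, $|B(0,t)\cap\{u<\delta\}|\lesssim_{n,L}t^n\delta^\sigma$ for $\delta\le1\le t$. The set $\{u<\delta\}$ contains the $\delta/L$-neighborhood of $Z$, so
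\begin{equation}\label{eq:dim}
\dim_HZ\le n-\sigma<m+1.
\end{equation}

\subsection{Pointwise independence}
Let $c\in\R^p$ be a unit vector, and put $\alpha=\sum c_j\alpha_j$ and $\beta=\sum c_j\beta_j$. Then $V(R_i)\alpha^i\wedge\beta^i\to\mu$. The closed forms $\alpha^i$ are bounded independently of $i$ and $c$. If $\rho_\delta$ is a standard mollifier, Cartan's formula gives $\alpha^i-\alpha^i*\rho_\delta=d\tau$, where
\[
\tau(x)=\int\rho_\delta(z)\int_0^1\iota_z\alpha^i(x-tz)\,dt\,dz=O(\delta).
\]
Since $\beta^i$ is closed, for every test function $\varphi$ we have
\[
V(R_i)\int\varphi\,\alpha^i\wedge\beta^i=V(R_i)\int\varphi\,(\alpha^i*\rho_\delta)\wedge\beta^i+O(\delta),
\]
uniformly in $i$. For fixed $\delta$, a subsequence of $\alpha^i*\rho_\delta$ converges locally uniformly. Letting $i\to\infty$ and then $\delta\to0$, we obtain $\mu\le C|\sum c_jT_j|$, with $C$ independent of $c$.

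Let $t_j$ be the density of $T_j$ with respect to $\mu$. Using a countable dense set of unit vectors $c$, we conclude that $t_1(x),\dots,t_p(x)$ are linearly independent for $\mu$-a.e.\ $x$. By the differentiation theorem, $\mu$-a.e.\ $x$ also satisfies
\begin{equation}\label{eq:lebesgue}
|T_j-t_j(x)\mu|(B(x,r))=o\bigl(\mu(B(x,r))\bigr)\qquad\text{as }r\to0.
\end{equation}

\subsection{Completing the proof}
Fix such an $x$ in the support of $\mu$. Identify $(n-1)$-forms with vector fields, and let $E\subset\R^n$ be the span of the vectors $t_j(x)\wedge\theta$, where $\theta$ ranges over the constant $(k-1)$-forms. If a covector $\xi$ vanishes on $E$, then $t_j(x)\wedge\theta\wedge\xi=0$ for all $\theta$. The independent functionals $\zeta\mapsto t_j(x)\wedge\zeta$ on $k$-covectors therefore depend only on the restriction of $\zeta$ to $E$. Hence $p\le\binom{\dim E}k$, and so $\dim E\ge m+1$.

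Rescale $\mu|_{B(x,r)}$ to a probability measure on the open unit ball, and let $\mu'$ be any weak limit as $r\to0$. The fields $T_j\wedge\theta$ are divergence-free, so \eqref{eq:lebesgue} gives $\partial_e\mu'=0$ for all $e\in E$. Comparing disjoint translates of a ball, we get $\mu'(\overline B(0,\delta))\le C(n)\delta^{m+1}$ for $\delta<1/4$.

Choose $\gamma\in(n-\sigma,m+1)$, and then $\delta$ with $C(n)\delta^{m+1}<\delta^\gamma$. It follows that $\mu(B(x,\delta r))\le\delta^\gamma\mu(B(x,r))$ for all small $r$. Thus $\mu(B(x,r))=O(r^\gamma)$ at $\mu$-a.e.\ $x$. The mass distribution principle gives $\dim_HZ\ge\gamma$, contrary to \eqref{eq:dim}. \qed

\section{Extension of branched covers}\label{s:extension}

From now on $n\ge3$ and $I=[0,1]$. Manifolds are oriented, and manifolds, balls and maps are piecewise linear (PL) unless they are only said to be BLD or bi-Lipschitz. Besides regular neighborhoods and general position, we use the following facts of PL topology \cite{RS}.
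\begin{itemize}[leftmargin=2em]
\item Two orientation-preserving embeddings of a finite disjoint union of $d$-balls into the interior of a connected $d$-manifold, $d\ge2$, are ambient isotopic (the disc theorem).
\item An orientation-preserving homeomorphism of a sphere is isotopic to the identity.
\item The closed complement of a $d$-ball in a $d$-sphere is a ball, and the region between two strictly nested $d$-balls is a product.
\item Attaching a $d$-ball to a $d$-manifold along a boundary $(d-1)$-ball, or removing one which meets the boundary in a $(d-1)$-ball, does not change the manifold up to homeomorphism.
\end{itemize}

A map between manifolds of equal dimension is \emph{positive} if it is an orientation-preserving embedding on each top-dimensional simplex of some triangulation. A positive map is locally injective off the skeleton of codimension two. On compact sets it satisfies \eqref{eq:bld} for polyhedral metrics. We use the term BLD, in the sense of \eqref{eq:bld}, also for polyhedral manifolds with boundary.

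The goal of this section is Proposition \ref{prop:extension}. It can be viewed as a stable, $n$-dimensional form of the three-dimensional extension theorems of Berstein--Edmonds and Hirsch; see \cite{BE,HeR}.

\subsection{Sewing}
A \emph{slit} in a $d$-manifold is the image of $[-1,1]^{d-1}\times\{0\}$ under an embedding of $[-2,2]^d$ into its interior. Suppose that two positive maps, from $X$ and $X'$ to the same target, are injective near slits $\tau$ and $\tau'$ which have the same image. Cut along the slits, and glue each bank of $\tau$ to the opposite bank of $\tau'$, matching points with the same image. This \emph{sewing} produces a positive map on $X\#X'$.

If the second map is the identity of a sphere, we identify $X\#X'$ with $X$ by a homeomorphism which is the identity outside a ball around $\tau$. We call the result a \emph{stabilization} of the first map along $\tau$. It adds one preimage to almost every point. Stabilizations play the role of the simple covers of \cite{R85,PW}.

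Let $B_1,\dots,B_p$ be disjoint $n$-balls in $\Sp^n$, and let $M_p=\Sp^n\setminus\bigcup\intr B_j$. An \emph{island over $B_j$} of a map $g$ is a ball in the interior of the domain which is mapped onto $B_j$, and near which $g$ is injective.

\begin{lemma}\label{lem:tree}
Let $\Omega$ be a connected $n$-manifold, and let $g\colon\Omega\to\Sp^n$ be a positive map which takes the complement of finitely many disjoint islands into $M_p$. Let $e_j\ge0$ be the number of these islands over $B_j$. For each $j$, let $Q_j$ be an open subset of $\partial\Omega$ with $g(Q_j)\subset\partial B_j$, and let $\tau_j$ be a slit in $Q_j$ which has a neighborhood in $\Omega$ on which $g$ is injective.

Then there is a positive map $g'\colon\Omega\to M_p$ which equals $g$ outside a ball $D$. This ball meets $\partial\Omega$ in $(n-1)$-balls $D_j\subset Q_j$. Up to a homeomorphism of $D_j$ fixing $\partial D_j$, the map $g'|_{D_j}$ is obtained from $g|_{D_j}$ by stabilizing along $\tau_j$ and then $e_j$ more times.
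\end{lemma}

\begin{proof}
Choose a point inside each $\tau_j$. Choose also a point on the boundary of each island, so that the images of these points are distinct and lie outside $\bigcup g(\tau_j)$. Let $T$ be a tree which has the chosen points as its leaves, and which otherwise avoids $\partial\Omega$, the islands and the skeleton of codimension two. Then $g$ is locally injective along $T$, and maps all points of $T$ except the leaves into $\intr M_p$. Since $n\ge3$, a small perturbation of $T$ makes $g|_T$ injective. Hence $g$ is injective near $T'=T\cup\bigcup\tau_j$.

Let $D$ be a thin regular neighborhood of the union of $T'$ and the islands. This union is collapsible, so $D$ is a ball. It meets $\partial\Omega$ in balls $D_j$ around the slits. Attach to $D$ along $D_j$ a \emph{cap}, namely a thin $n$-ball in $B_j$ which meets $\partial B_j$ in $g(D_j)$. We obtain a ball $\widehat D$, to which $g$ extends by the inclusions of the caps. The preimage of $B_j$ in $\widehat D$ consists of one cap and $e_j$ islands.

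We next thicken $T'$ to a slit in $\widehat D$. Remove the interiors of the islands from $\Omega$, and take a smaller regular neighborhood of $T'$ in what remains. It is a ball which meets the boundary in one $(n-1)$-ball for each leaf. Each of these contains a slit, either $\tau_j$ or a small one around the leaf. By the disc theorem, we may identify the neighborhood with a cube, so that the $(n-1)$-balls lie in a row on one face and their slits lie in one hyperplane perpendicular to that face. In this hyperplane, take a comb-shaped $(n-1)$-ball whose teeth end in the slits, and prolong the teeth slightly into the caps and islands. The result is a slit $\Theta$ in $\widehat D$ near which $g$ is injective.

Sew $g|_{\widehat D}$ to the identity of $\Sp^n$ along $\Theta$. The new domain is a ball with the same boundary as $\widehat D$. The new preimage of $B_j$ consists of the cap, the $e_j$ islands, and the copy of $B_j$ in the added sphere. The teeth join the cap and each island to this copy by boundary connected sums. The preimage is therefore a single ball, and it meets the boundary in the same $(n-1)$-ball as the cap did.

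Removing these $p$ balls leaves a ball $D'$ which is mapped positively into $M_p$. Its boundary is obtained from $\partial D$ by sewing each $D_j$ to $\partial B_j$ along $\tau_j$, and then to the boundary spheres of the $e_j$ islands. The identity of the remaining part of $\partial D$ extends, by coning, first over the balls $D_j$ and then to a homeomorphism $D\to D'$. This defines $g'$.
\end{proof}

Let $S$ be an $(n-1)$-sphere and $Q$ an $(n-1)$-ball. We call positive maps $\varphi_0,\varphi_1\colon Q\to S$ \emph{equivalent} if some positive map $Q\times I\to S\times I$ equals $(\varphi_i,i)$ on $Q\times\{i\}$ and $\varphi_0\times\id$ on $\partial Q\times I$. By coning, precomposition with a homeomorphism fixing $\partial Q$ preserves the equivalence class.

\begin{lemma}\label{lem:unique}
Any two maps obtained from a positive map $Q\to S$ by the same number of stabilizations are equivalent.
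\end{lemma}

\begin{proof}
By induction, it suffices to show that stabilizations of equivalent maps are equivalent. Take an equivalence which is a product near both ends. Apply Lemma \ref{lem:tree} to it, with $\Omega=\intr Q\times I$, $M_2=S\times I$, no islands, and the two given slits.
\end{proof}

\subsection{Standard maps of hypersurfaces}
We now take $S=\R^{n-1}/\Gamma$, where $\Gamma$ is the orientation-preserving part of the group generated by the reflections in the hyperplanes $\{x_l=a\}$, $a\in\Z$. Thus $S$ is the double of the unit cube. Multiplication by a positive integer $m$ induces a positive map $[m]\colon S\to S$ which multiplies lengths by $m$; these are the Latt\`es maps of \cite{M}. We also fix a homeomorphism of $S$ with the double of an $(n-1)$-simplex $\sigma$.

We recall Alexander's construction \cite{A}. Let a $d$-manifold be decomposed into convex cells, and subdivide it barycentrically. Send the center of each $i$-cell to the $i$th vertex of the double of a $d$-simplex. Send each $d$-simplex affinely onto that half of the double for which the map preserves orientation. This defines a positive map.

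Let $F$ be an oriented hypersurface made of $(n-1)$-faces of a cubical grid, which we simply call \emph{faces}. Let $\psi\colon F\to S$ be its Alexander map. Almost every point of $S$ has $\kappa=2^{n-2}(n-1)!$ preimages in each face. For every integer $a\ge\kappa$ and every oriented face $Q$, taken up to translation and scaling, fix a map obtained from $\psi|_Q$ by $a-\kappa$ stabilizations. A \emph{weight} $w$ assigns an integer $w(Q)\ge\kappa$ to each face of $F$. The fixed maps with $a=w(Q)$ combine to a positive map $\psi_w\colon F\to S$.

\begin{lemma}\label{lem:lattes}
Let $w$ be a bounded weight and $m$ a power of two. There is a positive map $F\times I\to S\times I$ which equals $(\psi_{m^{n-1}w},0)$ on $F\times\{0\}$ and $([m]\circ\psi_w,1)$ on $F\times\{1\}$. Up to translation and scaling of $Q$, its restrictions to the sets $Q\times I$ belong to a finite family depending only on $n$, $m$ and $\sup w$.
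\end{lemma}

\begin{proof}
Let $A_l\colon S\to S$ be induced by doubling the $l$th coordinate. It maps each of the halves $\{x_l\le1/2\}$ and $\{x_l\ge1/2\}$ homeomorphically onto $S$ cut along the face $\{x_l=1\}$. So $A_l$ is obtained by sewing two identity maps.

Choose a small ball $\Delta\subset S$ which misses the images of the boundaries of the faces, and which is evenly covered by each of the finitely many fixed maps with $a\le\sup w$. Let $\beta$ be a stabilization of $\id_S$ which is the identity outside $\Delta$. By the disc theorem, $A_l$ and $\beta$ differ by orientation-preserving homeomorphisms of the domain and the target. These are isotopic to the identity, so some positive map $H\colon S\times I\to S\times I$ joins $\beta$ to $A_l$. Then $H\circ(\psi_w\times\id)$ joins $\beta\circ\psi_w$ to $A_l\circ\psi_w$.

On a face $Q$, the map $\beta\circ\psi_w$ is obtained from $\psi_w$ by $w(Q)$ stabilizations. By Lemma \ref{lem:unique}, it is equivalent there to $\psi_{2w}$. We have thus joined $\psi_{2w}$ to $A_l\circ\psi_w$. Since $[m]$ is a composition of $(n-1)\log_2m$ of the maps $A_l$, the lemma follows by iteration.
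\end{proof}

\subsection{The extension result}
Let $X\subset\R^n$ be an $n$-manifold which is a union of unit cubes of the standard grid. A collar $\partial X\times I$ attached to $X$ can be \emph{absorbed}: there is an orientation-preserving homeomorphism from the enlarged manifold onto $X$ which takes $(x,1)$ to $x$ and is locally $C(n)$-bi-Lipschitz. Indeed, the proof of the collar theorem in \cite{C} pushes along local collars, one at a time, by amounts given by a partition of unity. There are only finitely many configurations of cubes at a vertex, and distant vertices can be treated simultaneously. So a bounded number of uniformly bi-Lipschitz steps suffices.

Suppose that $\partial X$ is the disjoint union of hypersurfaces $F_1,\dots,F_p$. Each $F_j$ is tiled by faces, either of the unit grid or of a coarser grid of integer side $\lambda$. We orient $F_j$ either as the boundary of $X$ or oppositely, and fix a homeomorphism $\iota_j\colon S\to\partial B_j\subset\partial M_p$ which accordingly preserves or reverses orientation. Suppose also that the cubes of $X$ are partitioned into \emph{pieces} of at most $b$ cubes, such that:
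\begin{itemize}[leftmargin=2em]
\item each piece is connected through common faces of its cubes;
\item for each face of an $F_j$, the cubes of $X$ which have a face in it belong to one piece;
\item each piece contains a face of every $F_j$.
\end{itemize}
A weight on $\partial X$ is \emph{balanced} if, in each piece, its sum over the faces of $F_j$ is independent of $j$.

\begin{prop}\label{prop:extension}
There is $w_0=w_0(n,p,\lambda,b)$ such that for every bounded balanced weight $w\ge w_0$, there is a BLD map $X\to M_p$ which equals $\iota_j\circ\psi_w$ on each $F_j$. With $M_p$ and the $\iota_j$ fixed, its BLD constant depends only on $n,p,\lambda,b$ and $\sup w$.
\end{prop}

\begin{proof}
Attach $\partial X\times[0,3]$ to $X$ along $\partial X\times\{0\}$. Regard $\Sp^n$ as the double of an $n$-simplex whose first $n$ vertices span $\sigma$, with all the $B_j$ in the interior of the upper half. Decompose $X\cup(\partial X\times[0,1])$ into the unit cubes and the prisms $Q\times[0,1]$ over the faces, where $Q\times\{0\}$ is subdivided by the unit grid. Let $g$ be the Alexander map of this decomposition. On $\partial X\times\{1\}$ it equals $\psi$ followed by the folding map $S\to\sigma$.

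The sphere $\Sp^n$ cut along $\sigma$ is a ball bounded by the double of $\sigma$, and removing $\intr B_j$ from it leaves a product. Hence there is a map $E_j\colon S\times[1,2]\to\Sp^n\setminus\intr B_j$ which is the folding map at $1$, equals $\iota_j$ at $2$, and is injective on $S\times(1,2]$. The orientations can be matched because the folding map is unchanged when the halves of $S$ are exchanged. By the disc theorem, we may assume that the preimages of the other balls $B_l$ lie in the product of one open half of $S$ with $(1,2)$. Extend $g$ to $F_j\times[1,2]$ by the positive map $E_j\circ(\psi\times\id)$.

Fix a piece. Let $\Omega$ be the interior of the union of the piece and the prisms $Q\times[0,2]$ over its faces, together with the sets $\intr Q\times\{2\}$. Let $n_j$ be the number of its faces in $F_j$, and let $a$ be the number of its simplices which the Alexander map sends to the upper half. Each such simplex contains one island over every $B_j$. For $Q\subset F_l$, the set $Q\times[1,2]$ contains $\kappa$ islands over every $B_j$ with $j\ne l$. The rest of $\Omega$ is mapped into $M_p$. Thus $e_j=a+\kappa\sum_{l\ne j}n_l$, and $e_j+\kappa n_j$ is independent of $j$.

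Apply Lemma \ref{lem:tree} with small generic slits. We obtain a map of $\Omega$ into $M_p$ whose boundary values are iterated stabilizations of $\iota_j\circ\psi$. One face of $F_j$ now has multiplicity $\kappa+e_j+1$, and the others have multiplicity $\kappa$. These multiplicities are balanced, and they are bounded by some $w_0(n,p,\lambda,b)$. Each further application of Lemma \ref{lem:tree}, now without islands, adds one to the multiplicity of one freely chosen face of every $F_j$. In this way we reach any balanced $w\ge w_0$.

All changes take place in a compact subset of $\Omega$, so the maps on different pieces still fit together. On $\partial X\times[2,3]$ we use Lemma \ref{lem:unique} to pass to $\iota_j\circ\psi_w$, mapping into a collar attached to $M_p$. Up to translation there are only finitely many weighted pieces, and we make the same choices for translates. The map is then BLD with a constant of the stated kind. It remains to absorb the collars.
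\end{proof}

\section{The examples}\label{s:examples}

\subsection{Colored grids}
Fix $q\ge3$ and a large integer $\lambda$. We use nested grids in $\R^n$, in which the closed cubes of \emph{level} $k\ge0$ have side $\lambda^k$. The words parent, child and sibling have their usual meaning. Each cube will either be \emph{free} or have one of the colors $1,\dots,q$. We let $U_k^j$ be the union of the cubes of level $k$ and color $j$, and we tile $F_k^j=\partial U_k^j$ by faces of level $k$. A family of cubes is \emph{connected} if it is connected through common faces.

\begin{lemma}\label{lem:grids}
There is $c_0=c_0(n,q)$ with the following property. For all integers $d_k$, $k\ge1$, with $c_0\lambda^{n-1}\le d_k\le\lambda^n-c_0\lambda^{n-1}$, there are colored grids such that:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
\item The sets $U_k^1,\dots,U_k^q$ are disjoint $n$-manifolds. Every cube of level $k$ which meets $U_{k+1}^j$ has color $j$. The cube $[0,1]^n$ is free.
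\item A free cube of level $k\ge1$ has exactly $d_k$ free children, and they form a connected family.
\item Every face of $F_k^j$ lies between two siblings. Every free cube of level $k+1$ contains such a face for each $j$.
\item In a free cube of level $k+2$, the cubes of level $k$ which have color $j$ and a free parent form a connected family.
\end{enumerate}
\end{lemma}

\begin{proof}
We start at a high level with all cubes free and work downwards. At the end we translate so that $[0,1]^n$ is free. As all the conditions are local, a diagonal argument then gives infinitely many levels.

The children of a colored cube inherit its color. Let $P$ be a free cube of level $k+1$, and index its children by $x\in\{1,\dots,\lambda\}^n$. We color them in three steps.
\begin{enumerate}[label=(\alph*),leftmargin=2.5em]
\item The children which meet $U_{k+1}^j$ get color $j$. We call them \emph{layer cubes}.
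\item The children which have $n-1$ coordinates equal to $4j$, and the remaining one in $[3,\lambda-2]$, get color $j$. They form a cross with $2n$ arms. An arm is prolonged to the face of $P$ at which it points if the cube across this face has color $j$ or is a free sibling of $P$.
\item We add cubes of the box $\{4q,\dots,\lambda-2\}^n$ to the cross of color $q$, one at a time and in order of increasing coordinate sum, until exactly $d_{k+1}$ children remain free.
\end{enumerate}
Steps (a) and (b) color at most $C(n,q)\lambda^{n-1}$ children, and at most $C(n,q)\lambda^{n-1}$ children lie outside the box. So (c) is possible if $c_0$ is large.

Call the union of the cubes which receive color $j$ in (b) and (c) the \emph{$j$-body} of $P$. It is a union of boxes containing the child $(4j,\dots,4j)$, and is therefore a ball. If $j<l$, then a cube of the $j$-body has $n-1$ coordinates equal to $4j$, while a cube of the $l$-body has $n-1$ coordinates at least $4l$. Since $n\ge3$, these cubes are disjoint. The union of $U_{k+1}^j$ and its layer cubes is a regular neighborhood of $U_{k+1}^j$, hence a manifold. Bodies are attached to it and to each other only at the ends of prolonged arms, and only when the colors agree. This proves (i).

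For (ii), observe first that a free child stays free when a coordinate $1$ or $\lambda$ is changed to $2$ or $\lambda-1$, respectively. It then suffices to show that every free $x\in\{2,\dots,\lambda-1\}^n$ other than $(\lambda-1,\dots,\lambda-1)$ has a free neighbor $x+\mathbf e_i$ in the same range. Suppose not. These neighbors touch each other, so they lie in one body, say of color $j$. If all $x_i\ge4j$, then $x$ lies in this body too. Hence $x_l<4j$ for some $l$. If $x_i<\lambda-1$ for some $i\ne l$, then $x+\mathbf e_i$ lies on an arm in direction $l$. This forces $x_i=4j-1$ and $x_{i'}=4j$ for any third index $i'$. Exchanging $i$ and $i'$ gives a contradiction. So $x+\mathbf e_l$ has $n-1$ coordinates equal to $\lambda-1$ and lies in no body, again a contradiction.

The rules are symmetric across the faces of $P$, in the following sense:
\begin{equation}\label{eq:mirror}
\parbox{0.8\textwidth}{two non-siblings with a common face are either both free or have the same color.}
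\end{equation}
If one of the parents is colored, this follows from (a). If both parents are free, then one of the two cubes meets $U_{k+1}^j$ exactly when the other does, and the prolonged arms match. This gives the first part of (iii). For the second, the free child $(4j-1,4j-1,4j,\dots,4j)$ has a face in common with the $j$-body.

For (iv), let $P$ be free of level $k+2$. By (ii) and (b), the $j$-bodies of its free children form a connected family. The layer cubes over a face of $F_{k+1}^j$ in $P$ are joined to this family by an arm. Any other layer cube $x$ of color $j$ in $P$ meets a cube $P'$ of level $k+1$ and color $j$. By \eqref{eq:mirror}, we may reflect $P'$ in the walls of $P$ and assume that $P'\subset P$. A shortest chain of adjacent cubes from $x$ into $P'$ stays in $P$, and all its cubes meet $P'$. They therefore have color $j$. The last of them before the chain enters $U_{k+1}^j$ lies over a face of $F_{k+1}^j$, which proves (iv).
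\end{proof}

\subsection{The proof of Theorem \ref{thm:existence}}
Let $q$ be the number of points of $Y$. Choose a smooth function $h$ on $[1,\infty)$ with $h(1)=1$ which is comparable to $(v(t)/t)^{1/(n-1)}$. By \eqref{eq:growth}, $h$ is bounded. Thus $\Sp^{n-1}\times[1,\infty)$ with the metric $dt^2+h(t)^2g_{\Sp^{n-1}}$ is conformal to a half-cylinder, and so to a punctured ball. Let $N$ be $\Sp^n\setminus Y$ with a conformal metric which has this form near each puncture. Then $N$ is complete. By \eqref{eq:growth}, both $V(r)$ and $v(r)$ are comparable to $1+\int_1^rv(t)\,dt/t$.

The manifold $N$ is bi-Lipschitz equivalent to the space $N'$ obtained by attaching to $M_q$, along the maps $\iota_j$, $q$ copies of $S\times[1,\infty)$ with the metric $dt^2+h(t)^2g_S$. It suffices to construct a BLD map $f\colon\R^n\to N'$.

Let $\Lambda_k$ be the power of two with $\Lambda_k\le\lambda^k/h(\lambda^k)<2\Lambda_k$, so that $\Lambda_0=1$. Put $m_k=\Lambda_{k+1}/\Lambda_k$. Then $m_k^{n-1}$ is comparable to $\lambda^nv(\lambda^k)/v(\lambda^{k+1})$, and \eqref{eq:growth} gives
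\[
\lambda^{n-1+\eps}\lesssim m_k^{n-1}\lesssim\lambda^{n-\eps},
\]
with constants independent of $k$ and $\lambda$. Fix $\lambda$ so large that every $m_k$ is an integer and Lemma \ref{lem:grids} applies with $d_{k+2}=m_k^{n-1}$ and $d_1=d_2$.

Let $X$ be the union of the free unit cubes, and let $X_k^j=U_k^j\setminus\intr U_{k+1}^j$. By (i), these sets are manifolds, with $\partial X=\bigcup_jF_0^j$ and $\partial X_k^j=F_k^j\cup F_{k+1}^j$. The set $U_{k+1}^j$ has distance at least $\lambda^k$ from the free cube of level $k$ which contains $[0,1]^n$. Hence $X$ and the $X_k^j$ form a locally finite cover of $\R^n$ with disjoint interiors. We orient each $F_k^j$ as the boundary of its free side.

Fix a large integer $w_*$. For each free cube of level $k+1$ and each $j$, distribute the total weight $w_*$ as evenly as possible among the faces of $F_k^j$ in that cube. Their number is between $1$ and $n\lambda^n$. By (iii), this defines a weight $w_k\le w_*$ on every $F_k^j$. We take $w_*$ so large that all weights exceed the constants $w_0$ in the two applications of Proposition \ref{prop:extension} below.

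Partition $X$ into pieces according to the parents of its cubes. By (ii) and (iii), Proposition \ref{prop:extension} applies with $p=q$, and the weight of level zero is balanced. This defines a BLD map $f\colon X\to M_q$.

Partition $X_k^j$ into pieces according to the grandparents of its cubes. After scaling by $\lambda^{-k}$, properties (iii) and (iv) show that Proposition \ref{prop:extension} applies with $p=2$ and $b=\lambda^{2n}$. In each piece, the sum of $w_k$ over $F_k^j$ is $d_{k+2}w_*$, and the sum of $w_{k+1}$ over $F_{k+1}^j$ is $w_*$. Thus $w_k$ and $m_k^{n-1}w_{k+1}$ together form a balanced weight. We apply the proposition, use Lemma \ref{lem:lattes} on a collar attached along $F_{k+1}^j$, and absorb this collar. We obtain maps $g_k^j\colon X_k^j\to S\times I$ with
\[
g_k^j=(\psi_{w_k},0)\ \text{ on }F_k^j,\qquad g_k^j=([m_k]\circ\psi_{w_{k+1}},1)\ \text{ on }F_{k+1}^j.
\]
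The numbers $m_k$ and the weights are bounded. Hence the Jacobians of these maps are positive, and all singular values of their derivatives are comparable to $\lambda^{-k}$ a.e., uniformly in $k$.

On $X_k^j$, let $f$ be the composition of $g_k^j$ with the map
\[
(y,t)\mapsto\bigl([\Lambda_k]y,\ \lambda^k+t(\lambda^{k+1}-\lambda^k)\bigr)
\]
from $S\times I$ into the $j$th end of $N'$. As $\Lambda_kh(\lambda^k)$ is comparable to $\lambda^k$, the latter map multiplies lengths in all directions by factors comparable to $\lambda^k$, uniformly in $k$. So $f$ satisfies \eqref{eq:bld} with a single constant on all the sets $X$ and $X_k^j$. The definitions agree on $F_0^j$ because $\Lambda_0=1$, and on $F_{k+1}^j$ because $[\Lambda_k]\circ[m_k]=[\Lambda_{k+1}]$. Thus $f$ is BLD.

The resulting map $\R^n\to N$ is onto by \eqref{eq:lift}. Since the metric of $N$ is conformal to the spherical one, it is a quasiregular map into $\Sp^n$ which omits exactly $Y$. \qed

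\begin{thebibliography}{99}

\bibitem{A} J.~W. Alexander, Note on Riemann spaces, \emph{Bull. Amer. Math. Soc.} 26 (1920).

\bibitem{AC} H.~W. Alt and L.~A. Caffarelli, Existence and regularity for a minimum problem with free boundary, \emph{J. Reine Angew. Math.} 325 (1981).

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler, Dimensional estimates and rectifiability for measures satisfying linear PDE constraints, \emph{Geom. Funct. Anal.} 29 (2019).

\bibitem{BGM} A. Berdnikov, L. Guth and F. Manin, Degrees of maps and multiscale geometry, \emph{Forum Math. Pi} 12 (2024).

\bibitem{BE} I. Berstein and A.~L. Edmonds, On the construction of branched coverings of low-dimensional manifolds, \emph{Trans. Amer. Math. Soc.} 247 (1979).

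\bibitem{BH} M. Bonk and J. Heinonen, Quasiregular mappings and cohomology, \emph{Acta Math.} 186 (2001).

\bibitem{BP} M. Bonk and P. Poggi-Corradini, The Rickman--Picard theorem, \emph{Ann. Acad. Sci. Fenn. Math.} 44 (2019).

\bibitem{C} R. Connelly, A new proof of Brown's collaring theorem, \emph{Proc. Amer. Math. Soc.} 27 (1971).

\bibitem{DT} E. DiBenedetto and N.~S. Trudinger, Harnack inequalities for quasi-minima of variational integrals, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1 (1984).

\bibitem{DP} D. Drasin and P. Pankka, Sharpness of Rickman's Picard theorem in all dimensions, \emph{Acta Math.} 214 (2015). Theorem numbers refer to arXiv:1304.6998.

\bibitem{EL} A. Eremenko and J.~L. Lewis, Uniform limits of certain $A$-harmonic functions with applications to quasiregular mappings, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 16 (1991).

\bibitem{HP} S. Heikkil\"a and P. Pankka, De Rham algebras of closed quasiregularly elliptic manifolds are Euclidean, \emph{Ann. of Math.} 201 (2025).

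\bibitem{HeR} J. Heinonen and S. Rickman, Geometric branched covers between generalized manifolds, \emph{Duke Math. J.} 113 (2002).

\bibitem{HoR} I. Holopainen and S. Rickman, A Picard type theorem for quasiregular mappings of $\R^n$ into $n$-manifolds with many ends, \emph{Rev. Mat. Iberoamericana} 8 (1992).

\bibitem{KO} I. Kangasniemi and J. Onninen, Quasiregular values and Rickman's Picard theorem, arXiv:2303.17653.

\bibitem{KZ} I. Kangasniemi and Y. Zhu, The Great Picard theorem for quasiregular values, arXiv:2610.27976.

\bibitem{LP} E. Le Donne and P. Pankka, Closed BLD-elliptic manifolds have virtually Abelian fundamental groups, arXiv:1312.1308.

\bibitem{MV} O. Martio and J. V\"ais\"al\"a, Elliptic equations and maps of bounded length distortion, \emph{Math. Ann.} 282 (1988).

\bibitem{M} V. Mayer, Uniformly quasiregular mappings of Latt\`es type, \emph{Conform. Geom. Dyn.} 1 (1997).

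\bibitem{PS} P. Pankka and E. Soultanis, Pull-back of metric currents and homological boundedness of BLD-elliptic spaces, arXiv:1809.03009.

\bibitem{PW} P. Pankka and J.-M. Wu, Quasiregular cobordism theorem, arXiv:1904.09095.

\bibitem{P} E. Prywes, A bound on the cohomology of quasiregularly elliptic manifolds, \emph{Ann. of Math.} 189 (2019).

\bibitem{R80} S. Rickman, On the number of omitted values of entire quasiregular mappings, \emph{J. Analyse Math.} 37 (1980).

\bibitem{R85} S. Rickman, The analogue of Picard's theorem for quasiregular mappings in dimension three, \emph{Acta Math.} 154 (1985).

\bibitem{Rbook} S. Rickman, \emph{Quasiregular mappings}, Springer, 1993.

\bibitem{RS} C.~P. Rourke and B.~J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\end{thebibliography}

\end{document}
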